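\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\numberwithin{equation}{section}

\title[Ergodicity for incompressible flows]
{Ergodicity and nonzero Lyapunov exponents for three-dimensional incompressible flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a $C^1$ generic divergence-free vector field on a closed three-manifold is ergodic. No dominated splitting is assumed and singularities are allowed. We also prove that the ergodic fields with nonzero Lyapunov exponents are $C^1$ dense. As a corollary, a $C^1$ generic area-preserving diffeomorphism of a closed surface is ergodic. This gives the incompressible counterpart of \cite{A}, \cite{ARS} and solves the two-dimensional case of Problem 5 in \cite{Cr}.
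\end{abstract}

\maketitle

\section{Introduction}

\noindent
Araujo \cite{A} showed that, unless there are infinitely many sinks, almost every orbit of a $C^1$ generic surface diffeomorphism converges to one of finitely many hyperbolic attractors. Arbieto, Rojas and Santiago \cite{ARS} extended this dichotomy to three-dimensional flows with singularities. These results describe Lebesgue almost every orbit by dividing the manifold into basins. An incompressible flow has no proper attractor, and the corresponding question is whether the whole manifold is a single statistical basin, that is, whether the flow is ergodic.

Generic conservative homeomorphisms are ergodic by Oxtoby and Ulam \cite{OU}, whereas KAM theory forbids this in high regularity. In the $C^1$ topology generic conservative systems are transitive \cite{BC}, \cite{B2}, and Avila, Crovisier and Wilkinson \cite{ACW} proved that generic conservative diffeomorphisms with positive metric entropy are ergodic. Their proof rests on a dominated splitting. But a generic area-preserving diffeomorphism or incompressible three-dimensional flow that is not Anosov has zero exponents almost everywhere \cite{Bo}, \cite{B1}, \cite{AB}. In these dimensions, therefore, generic ergodicity was known only for Anosov systems. Ergodic examples with nonzero exponents exist on every manifold \cite{K}, \cite{HPT}, and islands of positive entropy can be created near elliptic points \cite{BT}. Here we prove generic ergodicity for all three-dimensional incompressible flows. Higher dimensions are not treated.

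Throughout, $M$ is a closed connected three-manifold with a smooth volume form $m$ of total mass one. An \emph{incompressible flow} is a $C^1$ vector field $X$ on $M$ with zero divergence. These fields form a Baire space for the $C^1$ topology, and a property is \emph{$C^1$ generic} if it holds on a residual subset. We say that $X$ is \emph{ergodic} if every measurable set invariant under its flow $X_t$ has volume $0$ or $1$.

\begin{thmA}
A $C^1$ generic incompressible three-dimensional flow is ergodic.
\end{thmA}

Thus the volume is the only physical measure, and its basin has full measure.

The obstacles are those met in \cite{ARS}: lack of domination, and singularities. We overcome them by leaving the class $C^1$ for a moment. A small Lipschitz perturbation can replace a tangency by a corner, across which the unstable direction jumps over the stable one. We show that this can be done along all orbits at once, and that the resulting flow is ergodic. Its smoothings are then almost ergodic, which suffices for Theorem A.

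Several ingredients have known ancestors. Piecewise linear hyperbolic maps go back to Wojtkowski \cite{W}, and the density of domination among discontinuous linear cocycles is due to Cong \cite{Co}. Our way of removing the last tangencies is modelled on Thurston's jiggling \cite{Th}. The measure estimate in the proof of ergodicity is the tail bound of Sinai and Chernov \cite{SC}.

The construction can be iterated with smaller and smaller corners. We say that $X$ has \emph{nonzero Lyapunov exponents} if the two exponents of its linear Poincar\'e flow are nonzero almost everywhere.

\begin{thmB}
Every incompressible three-dimensional flow can be $C^1$ approximated by ergodic ones with nonzero Lyapunov exponents.
\end{thmB}

\begin{corollary}
On a closed connected surface with an area form, a $C^1$ generic area-preserving diffeomorphism is ergodic, and the ergodic ones with nonzero Lyapunov exponents are $C^1$ dense.
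\end{corollary}

\begin{proof}
Smooth area-preserving maps are dense \cite{Ze}. Suspend one of them and apply Theorem B. The new return map preserves an area form that is $C^1$ close to the given one. By \cite{DM}, a conjugacy $C^1$ close to the identity makes the two forms proportional. This proves density. Ergodicity is a $G_\delta$ property, as in the proof of Theorem A below.
\end{proof}

\section{Proof of theorems A and B}

\noindent
By \cite{Zu}, \cite{R} and the pasting lemma \cite{AM}, it suffices to perturb a smooth incompressible flow $X_0$ whose singularities are hyperbolic, with simple eigenvalues, and which is linear near them.

Up to reversing and rescaling time, each singularity has a \emph{box} $\{(z,x)\in\R^2\times\R:|z|\le1,\ |x|\le1\}$ in which $X_0=(\Lambda z,x)$. The eigenvalues of $\Lambda$ have real parts $-a,-b<0$, with $a\le b$ and $a+b=1$. Orbits enter through the \emph{side} $|z|=1$ and leave through the \emph{lids} $x=\pm1$. The stable manifold meets the side in a \emph{circle}, and the two \emph{separatrices} leave through the centers of the lids. Everything said about boxes is to be read backwards for singularities of the other index.

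An orbit entering at $(z,x)$ makes a \emph{crossing of height $|x|$} and leaves at $\zeta=e^{-\Lambda\log|x|}z$. We have $|\partial_x\zeta|=|\Lambda\zeta|/|x|\ge C^{-1}|x|^{-a}$, while the derivative along the circle is $O(|x|^a)$. For a $2\times2$ matrix $A$, let $s(A)$ be its most contracted line and $u(A)$ the image of its most expanded line. Then the derivative $\Pi$ of the crossing satisfies, uniformly as $x\to0$,
\begin{equation}\label{cross}
\|\Pi\|\to\infty,\qquad s(\Pi)\to\text{the tangent to the circle},\qquad\angle(u(\Pi),\Lambda\zeta)\to0.
\end{equation}

Fix a compact transverse surface $\Sigma$ with boundary, made of discs in the lids, thin annuli around the circles, and a finite union of discs $\Sigma_1$ away from the boxes. The annuli flow into the interior of the discs in the lids. Fix a smooth compact region $\Sigma^\circ\subset\operatorname{int}\Sigma_1$ whose interior meets every orbit segment that spends time $1$ outside the boxes or that joins two crossings. The \emph{length} $|I|$ of a segment $I$ is its number of passages through $\Sigma^\circ$. Give $\Sigma$ a metric whose area form is the flux of $X_0$, so that all holonomies have determinant $\pm1$.

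An \emph{impulse} is the time-one map of a Lipschitz Hamiltonian vector field $\xi$, either autonomous or smooth, supported in the interior of $\Sigma_1$ or of a lid. Its \emph{size} is the Lipschitz constant of $\xi$ and its \emph{displacement} is $\sup|\xi|$. Impulses with disjoint supports count as one. A \emph{system} is $X_0$ together with a finite sequence of impulses, applied at each passage through $\Sigma$. New impulses are put last on $\Sigma_1$, and next to the box on the lids.

Adding the fields $\xi$ to $X_0$ in consecutive slices of a fixed flow box over $\Sigma$ realizes a system as a Lipschitz divergence-free field. When the displacements are small, its Lipschitz distance to $X_0$ is at most a constant times the total size. A \emph{smoothing} of a system is obtained by mollifying the Hamiltonians. Smoothings obey the same bound. Their flows converge uniformly on bounded time intervals, and the derivatives of their holonomies converge in measure.

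A system is \emph{piecewise smooth} if the composition of its impulses is piecewise smooth with respect to finitely many arcs, called \emph{corners}, except at finitely many \emph{vertices}. Near a vertex it is composed of smooth maps and one homogeneous map of degree one. Our vertices will be the centers of the lids and some points on a finite set $P$ of periodic orbits.

An \emph{$\eta$-chain} is an orbit segment that may jump by at most $\eta$ after each passage through $\Sigma_1$, except in a fixed small neighborhood of $P$. For a chain $I$ avoiding corners and vertices, $A_I$ is the product of the derivatives of the holonomies and impulses along it. We call $I$ \emph{$(K,\lambda)$-hyperbolic} if any two consecutive subchains $J,J'$ with ends on $\Sigma$ satisfy
\begin{equation}\label{hyp}
\|A_J\|\ge e^{\lambda|J|-K},\qquad\|A_{J'}A_J\|\ge e^{-K}\|A_{J'}\|\,\|A_J\|.
\end{equation}
A system is \emph{$(K,\lambda)$-hyperbolic off $Z$} if, for some $\eta>0$, so is every $\eta$-chain avoiding $Z$. It is \emph{hyperbolic} if this holds with $Z=\emptyset$ for some $K,\lambda>0$.

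For matrices of determinant $\pm1$ we have
\begin{equation}\label{dir}
\sin\angle(u(BA),u(B))\le\frac{\|A\|}{\|B\|\,\|BA\|},\qquad
\sin\angle(s(BA),s(A))\le\frac{\|B\|}{\|A\|\,\|BA\|}.
\end{equation}
If $w\in u(A)$ is a unit vector and $\ell$ is a unit covector with kernel $s(B)$, then
\begin{equation}\label{trans}
\|BJA\|\ge|\ell(Jw)|\,\|B\|\,\|A\|.
\end{equation}
When $\|J\|\le2$, the ratio $\|BJA\|/(\|B\|\,\|A\|)$ differs from $|\ell(Jw)|$ by $O(\|A\|^{-2}+\|B\|^{-2})$. The first lemma is a form of the avalanche principle \cite{GS}.

\begin{lemma}\label{glue}
For each $c\in(0,1)$ there is $R(c)$ with the following property. Let a chain be cut into pieces with matrices $B_1,\dots,B_p$, separated by matrices $J_i$ of norm at most $2$, such that
$$\|B_i\|\ge R(c),\qquad\|B_{i+1}J_iB_i\|\ge c\|B_{i+1}\|\,\|B_i\|.$$
Then its matrix has norm at least $(c/2)^{p-1}\prod\|B_i\|$. If the pieces are $(K,\lambda)$-hyperbolic, the chain is hyperbolic with constants depending only on $c,K,\lambda$.
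\end{lemma}

\begin{proof}
Let $P_i$ be the product up to $B_i$. If $\|P_i\|\ge(c/2)\|B_i\|\,\|P_{i-1}\|$, then $u(P_i)$ is within $O(c^{-1}R^{-2})$ of $u(B_i)$ by \eqref{dir}, and \eqref{trans} gives the same inequality for $i+1$. This proves the first claim.

A subchain begins and ends with parts of pieces. By \eqref{hyp} and \eqref{dir}, a part whose norm exceeds a threshold depending on $K,c$ has almost the same relevant line, $u$ or $s$, as the whole piece. Any other part has bounded norm and length, and may be discarded. Exponential growth follows, since the $i$-th piece $I_i$ has $\log\|B_i\|\ge\max(\log R,\lambda|I_i|-K)$ and we may take $R\ge(4/c)^2$.

For the second inequality in \eqref{hyp}, suppose the cut divides a piece into two parts above the threshold. Then $u(A_J)$ and $s(A_{J'})$ are close to the lines of these parts, which are transverse by \eqref{hyp}. Otherwise we move the cut to an end of the piece, at bounded cost, and use the hypothesis there.
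\end{proof}

\begin{lemma}\label{junction}
Given $\eps>0$ there is $c>0$ such that, for any $64$ pairs $(w,\ell)$ of a unit vector and a unit covector, some nilpotent $N$ with $\|N\|\le\eps$ satisfies $|\ell(w\pm Nw)|\ge4c$ for every pair and both signs.
\end{lemma}

\begin{proof}
Choose a unit vector $e$ uniformly transverse to all the $w$ and $\ker\ell$, and put $Nv=t\det(e,v)e$. Each $\ell(w\pm Nw)$ is affine in $t$, with slope bounded away from zero. Choose $t\in[0,\eps]$ away from the at most $128$ roots.
\end{proof}

\begin{lemma}\label{gp}
Consider a piecewise smooth system, a finite union $Y\subset\Sigma$ of smooth compact arcs and an open set $W\subset\Sigma_1$. After adding a generic $C^\infty$ small impulse supported in $W$:
\begin{enumerate}
\item no periodic orbit through $W$ meets $Y$;
\item no orbit visits $Y$ three times with a passage through $W$ between consecutive visits;
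\item once a separatrix has passed through $W$, it neither meets $Y$ nor falls into a singularity.
\end{enumerate}
Suppose also that orbits and separatrices visit $Y$ at most $k_0$ times without passing through $W$. Then there is $k=k(k_0)$ such that for each $L$, if $\eta$ is small, an $\eta$-chain of length $L$ comes within $\eta$ of $Y$ at most $k$ times.
\end{lemma}

\begin{proof}
Fix one of the countably many sequences of smooth pieces that a segment can follow. A segment starting on $Y$ depends on one parameter, and a separatrix on none. Closing up imposes two equations. A further visit to $Y$, or to a circle, imposes one. Each equation is unfolded by a local translation at the preceding passage through $W$. These passages are distinct points if we take the least period in (1) and a nonperiodic segment in (2). Thus parametric transversality gives (1)--(3).

As $\eta\to0$, chains of length $L$ accumulate on orbits that may be broken at singularities. By (3), such a limit consists of one orbit segment and at most two pieces of separatrices. The last claim follows.
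\end{proof}

We next make the deep crossings of the boxes behave like hyperbolic blocks with known directions.

\begin{lemma}\label{sing}
Given a smooth system and $\eps,\theta,R>0$, one can add impulses of size $O(\eps)$, and find $\rho>0$, so that each crossing of height less than $\rho$ lies in a segment of bounded length with ends on $\Sigma^\circ$, called a \emph{singular piece}, with these properties. Singular pieces do not overlap. The matrix of each has norm at least $R$. Its lines $s$ and $u$ are within $\theta$ of lines that are locally continuous functions of its first and last point, respectively.

The impulses are either $C^\infty$ small or have arbitrarily small supports, and $\rho$ may be taken arbitrarily small. The properties persist under small jumps and $C^1$ small impulses on $\Sigma_1$.
\end{lemma}

\begin{proof}
By Lemma \ref{gp} we may assume that no separatrix falls into a singularity. Follow one from its lid. If the cocycle along it is bounded, insert at many passages small shears fixing the images of one line. In either case we obtain an initial segment, ending on $\Sigma^\circ$, whose matrix $B$ has norm as large as we wish. A small rotation at the first passage makes $s(B)=\ker\ell$ transverse to the eigenlines of $\Lambda$, with an angle independent of $\|B\|$.

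Put $n(\zeta)=\ell(\Lambda\zeta)$ and let the unit vector $e$ span $\ker n$. Then $\ell(e)\ne0$, and $n(\Lambda e)=-\det\Lambda\cdot\ell(e)\ne0$. On the lid take the Hamiltonian
$$\delta\,\kappa(\zeta/|\zeta|)\,n(\zeta)|n(\zeta)|,$$
cut off outside a tiny disc, where $\kappa$ is smooth and equals $\pm1$ near $e$ and near $-e$. Its time-one map $h$, the \emph{fold}, preserves the rays $\R^+(\pm e)$ and is smooth on each side of them. In sectors around these rays, near the center, it is a shear $\zeta\mapsto\zeta\pm\delta'|n(\zeta)|e$, with $\delta'$ proportional to $\delta$. There
$$\ell(Dh\,\Lambda\zeta)=n(\zeta)\pm\delta'\operatorname{sign}(n(\zeta))\,\ell(e)\,n(\Lambda\zeta).$$
Choose the sign on each ray so that the two terms have the same sign. Outside the sectors $|n(\zeta)|$ is comparable to $|\zeta|$. So for small $\delta$ we get $|\ell(Dh\,\Lambda\zeta)|\ge c_1|\zeta|$ near the center, with $c_1$ independent of $\|B\|$.

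By \eqref{cross} and \eqref{trans}, $\|B\,Dh\,\Pi\|\ge c_2\|B\|\,\|\Pi\|$ for small heights. By \eqref{dir}, the lines of this product are close to $u(B)$ and $s(\Pi)$. The singular piece runs from the last passage through $\Sigma^\circ$ before the crossing to the end of $B$. For small $\rho$ such pieces do not overlap, since distinct separatrices are disjoint and do not fall into singularities.
\end{proof}

A segment is \emph{ordinary} if it does not overlap any singular piece.

\begin{lemma}\label{per}
Given $L$, after adding impulses as small as we wish, the ordinary periodic orbits of period at most $L$ form a finite set $P$ with the following property. All segments in some neighborhood of $P$ are $(K,\lambda)$-hyperbolic for fixed $K,\lambda$. As their length grows, their lines $s$ and $u$ approach line fields, continuous off $P$, evaluated at their first and last points.
\end{lemma}

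\begin{proof}
After a generic impulse these orbits avoid the corners, are finite in number, and are saddles or nonresonant elliptic orbits (Lemma \ref{gp} and \cite{R}). The claim is standard for saddles.

Near an elliptic orbit, a small smooth impulse makes the return map a rigid rotation of large even order $Q$. In symplectic polar coordinates $(I,\vartheta)$, add the impulse with Hamiltonian $\delta I\cos Q\vartheta$, cut off near the center. For small $\delta$ it creates no new orbit of period at most $L$. The map $(I,\vartheta)\mapsto(I,Q\vartheta/2)$ has bounded derivative and inverse derivative. Near the center it locally conjugates the new return map to a linear saddle, up to sign. Lift the two eigendirections of that saddle.
\end{proof}

The following result repairs a system that is hyperbolic except on a rarely visited set.

\begin{theorem}\label{repair}
For all $K,\lambda,\eps,k$ there are $L_*,K',\lambda'$ with the following property. Let $g$ be a piecewise smooth system whose only corners are those of the folds. Let $Z\subset\operatorname{int}\Sigma_1$ be a compact subset of the region where jumps are allowed. Suppose that, for some $\eta>0$:
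\begin{enumerate}
\item[(a)] $g$ is $(K,\lambda)$-hyperbolic off $Z$;
\item[(b)] an $\eta$-chain of length $L_*$ comes within $\eta$ of $Z$, or of a corner, at most $k$ times;
\item[(c)] up to length $L_*$, the separatrices avoid $Z$ and the singularities.
\end{enumerate}
Then adding impulses supported near $Z$, of total size less than $\eps$ and arbitrarily small displacement, gives a piecewise smooth $(K',\lambda')$-hyperbolic system.
\end{theorem}

\begin{proof}
We add piecewise linear maps in $k$ rounds. Each round replaces $Z$ by a compact set in a small neighborhood of it, visited at most one time fewer, and changes $K,\lambda,L_*$ in a way that depends only on the constants. After $k$ rounds the set is not visited, so it is empty.

All new corners lie near the original $Z$. Hence by (b), along a given orbit segment of length $L_*$, the matrices of nearby chains have at most $q=q(k)$ limit values. We describe one round. Let $Z^+$ be a small compact neighborhood of $Z$.

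\smallskip
\emph{The possible directions.} Let $R_1$ be a large constant, fixed below, and choose $L_1$ with $e^{\lambda L_1-K}>2R_1$. We claim that each $z\in Z^+$ has a set $U(z)$ of at most $q$ lines with this property. If $I$ is a chain with small enough jumps that avoids $Z$, ends near $z$ and has $\|A_I\|\ge2e^KR_1$, then $u(A_I)$ is within $O(e^KR_1^{-2})$ of $U(z)$.

Indeed, follow each limit cocycle backwards from $z$ until its norm first exceeds $R_1$, which takes length at most $L_1$. Put the resulting line $u$ in $U(z)$, and apply \eqref{hyp} and \eqref{dir}. If the orbit of $z$ falls into a singularity before that, it does so along a two-dimensional manifold, by (c). In that case use the image of the tangent to the circle, which is the limit of $u$ by \eqref{cross}. Define $S(z)$ in the same way for the lines $s$ in the future. By compactness, one pair of such sets serves for all the points in any sufficiently small square.

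\smallskip
\emph{A piecewise linear commutator.} Let $\psi$ be odd and piecewise linear, supported in $[-2,2]$, with $\psi(y)=y$ on $[-1,1]$. Let $\Psi$ be its compactly supported primitive, and let $\beta$ be a bump function equal to $1$ on $[-5,5]$. For small $t,t'$, take the time-one maps of the Hamiltonians $t\Psi(y)\beta(x)$ and $t'\Psi(x)\beta(y)$, and form their commutator.

The two supports meet only where the maps are exact shears, so the commutator is piecewise linear and supported in $[-3,3]^2$. Its derivative takes values in a finite list of matrices that are polynomial in $(t,t')$ and equal the identity at $(0,0)$. On the \emph{core} $[-\frac12,\frac12]^2$ it is the commutator of two linear shears, namely, up to the signs of $t$ and $t'$,
$$\begin{pmatrix}1+tt'+t^2t'^2&-t^2t'\\ tt'^2&1-tt'\end{pmatrix}.$$
The coefficients of this polynomial span all $2\times2$ matrices.

In area-preserving coordinates, rescale this map by a small $\tau$ and place a copy at each point of $\frac\tau2\mathbb{Z}^2$ within $2\tau$ of $Z$. Give the copies independent parameters, uniform in $[-\delta,\delta]$. Group them into a bounded number of families with disjoint supports and compose the families. We obtain a piecewise linear map $h$ supported in $Z^+$, made of impulses of total size $O(\delta)$. Fix $\delta$ small compared with $\eps/k$ and $e^{-K}$.

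Every point within $\tau$ of $Z$ passes through the core of some copy. On a lattice square containing such points, $Dh$ is one of boundedly many polynomials in boundedly many parameters. Each of them reduces to the matrix above when the parameters of all copies but one vanish. So for unit $w$ and $\ell$, the polynomial $\ell(Dh\,w)$ has bounded degree and a coefficient bounded away from zero. The probability that $|\ell(Dh\,w)|<4c$ therefore tends to zero with $c$, uniformly in $w$ and $\ell$.

Each square shares parameters with boundedly many others. By the Lov\'asz local lemma \cite{AS}, there are $c=c(\delta,q)>0$ and a choice of parameters such that
\begin{equation}\label{lll}
|\ell(Dh\,w)|\ge4c\quad\text{within }\tau\text{ of }Z,\quad\text{whenever }\R w\in U,\ \ker\ell\in S.
\end{equation}
We may assume $c<e^{-K}/2$. The constant $c$ does not depend on $R_1$ or $\tau$. Now fix $R_1\ge R(c)$ so large that $e^KR_1^{-2}$ is negligible compared with $c$, and then take $\tau$ small.

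\smallskip
\emph{The new bad set.} Take $\eta'\ll\eta$ and $\tau\ll\eta'$. Let $Z'$ be the closure of the set of points of $Z^+$ from which some $\eta'$-chain of $g$ returns to $Z^+$ within length $L_1$. A chain with small jumps that passes $j$ times near $Z'$ can be continued, after the last of these passages, so as to pass once more through $Z^+$. Hence the bound on the number of visits drops by one, with $L_*$ replaced by $L_*-2L_1$.

Consider a chain of the new system, with tiny jumps, that avoids $Z'$. Cut it at its passages through $Z^+$. The pieces are chains of $g$ avoiding $Z$, and the inner ones are longer than $L_1$. We may enlarge $L_1$ so that their norms exceed $2e^KR_1$. Discard an end piece if its norm is smaller than this.

At a cut within $\tau$ of $Z$, the hypothesis of Lemma \ref{glue} follows from \eqref{lll} and \eqref{trans}. At any other cut the two adjacent pieces form a single chain of $g$ avoiding $Z$. There the hypothesis follows from \eqref{hyp}, because $\|Dh-\mathrm{Id}\|\ll e^{-K}$. So the new system is hyperbolic off $Z'$, with constants depending only on $K,\lambda,\eps,k$.
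\end{proof}

We now come to the main perturbation result.

\begin{theorem}\label{main}
Given a smooth system and $\eps>0$, one can add impulses of total size $O(\eps)$ and arbitrarily small displacement so as to obtain a piecewise smooth hyperbolic system.
\end{theorem}

\begin{proof}
Take $c$ from Lemma \ref{junction}. Put $R_0=R(c)/c^2$, choose an integer $n\ge R_0^4/\eps$, and take any $L\ge n+4$. Apply Lemma \ref{sing} with $R=R_0$ and $\theta\ll c^2$. Then apply Lemma \ref{per} with a bound on the period that exceeds the duration of every ordinary segment of length $L+1$.

\smallskip
\emph{Columns.} Choose a neighborhood $V$ of $P$ so small that an orbit meeting it stays in the neighborhood of Lemma \ref{per} for $L+1$ passages before and after. Cover the ordinary points of $\Sigma^\circ\setminus V$ by finitely many small discs $U_1,\dots,U_p$, away from $P$, none of which is met twice by an ordinary segment of length $L+1$.

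On each maximal ordinary segment, mark the ends. Then, for $i=1,\dots,p$ in turn, mark each passage through $U_i\cap\Sigma^\circ$ that is at least $L$ passages away from all those already marked. A \emph{column} is the ordinary segment between consecutive marks. Its length is at least $L$, unless it is a whole maximal ordinary segment.

A column longer than $2L$ meets $V$ and lies near $P$. Choose $L_2$ so that columns longer than $L_2$ have norm at least $R_0$ and lines within $\theta$ of the fields in Lemma \ref{per}. We call these columns \emph{long}.

Let $Y$ be the union of the following arcs: $\partial\Sigma^\circ$, the circles $\partial U_i$, the curves of height $\rho$, the parts of the corners met by crossings of height at least $\rho/2$, and a fine grid on $\Sigma_1$ outside a small neighborhood of $P$. We may take $Y$ disjoint from $P$. Apply Lemma \ref{gp} to $Y$ together with all the corners, with $W$ the complement of a small neighborhood of $P$.

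The \emph{type} of a passage records the components of $\Sigma\setminus Y$ visited within $L_3$ passages before and after it, without going past a singular piece. For large $L_3$ the type determines the nearby marks. If the grid is fine, it also determines, up to negligible errors, the matrices along the adjacent columns that are not long. For adjacent long columns and singular pieces it determines the relevant line up to $2\theta$. Only finitely many types are needed.

\smallskip
\emph{The planned insertions.} For each type of column with length between $L$ and $L_2$, consider $n+1$ consecutive passages in its interior. If the matrix between two of them has norm at least $R_0$, call that part the \emph{block}. Otherwise, plan to insert the shear
$$\begin{pmatrix}1&0\\ \pm R_0^2&1\end{pmatrix}$$
at the first passage. This amounts to inserting conjugates of its $n$-th root at $n$ passages, all with the same sign, each within $\eps$ of the identity. The resulting block has norm at least $R_0$ for both signs.

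By Lemma \ref{junction} and \eqref{trans}, plan an insertion $\mathrm{Id}\pm N$ at the beginning of the block and then another at its end. Each can be chosen to lose at most a factor $c$ in the product of the norms, whatever the signs. The column then has at most $8$ possible matrices, all of norm at least $c^2R_0=R(c)$.

A column shorter than $L$ is followed by a singular piece. Plan one such insertion between them and regard the two as a single piece. It has norm at least $cR_0$, and by \eqref{dir} its lines are known up to $O(\theta/c)$.

The orbit is now cut into pieces of norm at least $R(c)$, each with at most $8$ possible pairs of lines. Between consecutive pieces, plan a last insertion given by Lemma \ref{junction}. The hypotheses of Lemma \ref{glue} then hold for all choices of signs. Every insertion depends only on the type, once $L_3$ is large enough.

Each piece is hyperbolic with fixed constants. Indeed, it either lies near $P$, or is a product of boundedly many bounded matrices and at most one deep crossing. So any chain along which the plan is carried out is $(K,\lambda)$-hyperbolic. Enlarging $K$, this remains true if the plan fails along ordinary parts of bounded length at its two ends. The constants $K,\lambda$ are now fixed.

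\smallskip
\emph{Realization.} Let $\eta_0>0$ be small, and let $Z_1$ be the closed set of passages through $\Sigma^\circ$ adjacent to a passage within $2\eta_0$ of $Y$. Each insertion is planned on an open set. Take a smooth $\beta$ supported there and equal to $1$ near the points whose ordinary segment stays $\eta_0$ away from $Y$ for $L_3$ passages in both directions.

Let $\sigma$ be a $C^1$ periodic function with $\sigma''=\pm1$. In area-preserving coordinates in which the planned shear is vertical, of strength $t$, use the Hamiltonian
$$t\,\tau^2\,\beta(x,y)\,\sigma(x/\tau).$$
As $\tau\to0$, its displacement tends to zero and its size is $O(\eps)$. Where $\beta=1$, it performs the insertion with one of the two signs. For the $n$ shears of a block, transport one Hamiltonian by the holonomy. As $x$ is preserved, the $n$ signs agree. Only boundedly many of these impulses overlap at any point.

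By Lemma \ref{gp}, for any given $L_*$ and small enough $\eta_0$, chains of length $L_*$ with small jumps visit $Z_1$ a bounded number of times. They therefore pass a bounded number of times through the zones where some $\beta$ is not locally constant. These bounds do not depend on $L_*$, $\eta_0$ or $\tau$.

Outside these zones the system is piecewise smooth. Apply Lemma \ref{gp} there to the break lines of the functions $\sigma(x/\tau)$, counting only the first shear of each block. Take $W$ disjoint from a neighborhood of $P$ and from the interior of the stretches along which the shears of a block are spread, so that the signs still agree. Let $Z_2$ be a very thin compact neighborhood of these break lines. Then $Z=Z_1\cup Z_2$ satisfies (b) and (c) of Theorem \ref{repair}, with $k$ independent of $L_*$.

Finally, smooth $\sigma$ at a scale much smaller than the width of $Z_2$. A chain with small enough jumps that avoids $Z$ follows the plan, except along ordinary parts of bounded length at its ends. Here it matters that types do not look past singular pieces. So (a) holds. Since $K,\lambda,k$ were fixed before $L_*$, Theorem \ref{repair} applies.
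\end{proof}

The next result needs no transitivity assumption. The idea is that an invariant set must have a boundary of finite length, which hyperbolicity forbids.

\begin{theorem}\label{erg}
A piecewise smooth hyperbolic system is ergodic.
\end{theorem}

\begin{proof}
Replace $\Sigma$ by the two ends of its flow box, and let $\Phi$ be the first return map. Its steps are alternately the total impulse and a holonomy of $X_0$. It preserves area. The length of a segment is at least a constant times its number of steps, minus a constant. So after changing constants, \eqref{hyp} holds with lengths counted in steps.

The set $\mathcal S$ where $\Phi$ or $\Phi^{-1}$ is not smooth, together with $\partial\Sigma$, lies in finitely many Lipschitz arcs. Write $d(x)=\operatorname{dist}(x,\mathcal S)$. Then
\begin{equation}\label{area}
\operatorname{area}\{d<t\}\le Ct,
\end{equation}
and the first two derivatives of $\Phi^{\pm1}$ are bounded by a power of $1/d$. The exponents are nonzero by \eqref{hyp}. By Katok and Strelcyn \cite{KS}, almost every point has local stable and unstable manifolds, and these form absolutely continuous laminations.

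For a large constant $C_0$ put
$$G_\delta=\{x:\ d(\Phi^jx)\ge C_0\,\delta\,e^{-\lambda|j|}\text{ for all }j\in\mathbb{Z}\}.$$
By \eqref{area} and the invariance of area, the complement of $G_\delta$ has area $O(\delta)$.

\smallskip
\emph{Long invariant curves.} Let $s_n(y)=s(D\Phi^n(y))$. By \eqref{hyp}, a unit vector $v\in s_n(y)$ satisfies, for $0\le j\le n$,
$$|D\Phi^jv|\le\frac{\|D\Phi^{n-j}(\Phi^jy)\|}{\|D\Phi^n(y)\|}\le\frac{e^K}{\|D\Phi^j(y)\|}\le e^{2K-\lambda j}.$$
Fix a large $C_1$ and take $C_0\gg C_1$. If $x\in G_\delta$, the integral curve of $s_n$ through $x$ extends to length $C_1\delta$ on both sides, because its first $n$ images are too short to reach $\mathcal S$. Letting $n\to\infty$, we get a curve of the same size that is contracted exponentially. For almost every $x$ it lies in the stable manifold of $x$. Unstable curves are obtained in the same way.

If $C_0$ is large, the lines $s_n$ with $n$ large are almost constant on the ball $B(x,2C_1\delta)$. Indeed, by \eqref{dir} they are determined, up to a small error, by the steps taken until the norm first exceeds a fixed large bound. There are boundedly many such steps. The derivative of each varies little at scales much smaller than $d$, unless it is a deep crossing. A deep crossing can only be the last step, and then only its line $s$ matters. That line varies little at such scales, by \eqref{cross} and its time reversal.

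The same holds for the unstable lines, and by \eqref{hyp} the two directions make an angle bounded below. So if $C_1$ is large and $x,y\in G_\delta$ are within $\delta$ of each other, the unstable curve of $x$ crosses the stable curve of $y$.

\smallskip
\emph{Bounded variation.} Let $\varphi$ be continuous on $\Sigma$ and let $\bar\varphi$ be its Birkhoff average. By Hopf's argument and absolute continuity, $\bar\varphi(x)=\bar\varphi(y)$ for almost every such pair $x,y$. Therefore
$$\iint_{\operatorname{dist}(x,y)<\delta}|\bar\varphi(x)-\bar\varphi(y)|\,dx\,dy\le C\delta^2\operatorname{area}(\Sigma\setminus G_\delta)=O(\delta^3).$$
Hence the mollifications of $\bar\varphi$ at scale $\delta$ have gradients bounded in $L^1$, and $\bar\varphi$ has bounded variation on $\operatorname{int}\Sigma$. For almost every $t$, the invariant set $\{\bar\varphi>t\}$ has finite perimeter. Its essential boundary $\Gamma$ is rectifiable, of length equal to that perimeter (\cite{AFP}, Theorems 3.40, 3.59 and 3.61).

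\smallskip
\emph{The boundary has zero length.} Holonomies and impulses are locally bi-Lipschitz, so they preserve $\Gamma$. Now let $\Phi$ denote the first return to $\operatorname{int}\Sigma$, which is injective. Let $v$ be the unit tangent to $\Gamma$. The area formula gives, for each $n\in\mathbb{Z}$,
\begin{equation}\label{length}
\int|D\Phi^nv|\,d\mathcal H^1\le\mathcal H^1(\Gamma)<\infty,
\end{equation}
the integral being over the part of $\Gamma$ where $\Phi^n$ is defined. At almost every point of $\Gamma$, this tangential derivative is computed with one smooth piece at each corner met. It is thus given by a limit of matrices of chains, and \eqref{hyp} applies to it. The orbits of the vertices meet $\Gamma$ in a countable set, which we ignore.

At a point whose orbit returns infinitely often in both directions, \eqref{hyp} gives
$$|D\Phi^nv|+|D\Phi^{-n}v|\ge C^{-1}e^{\lambda n}$$
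for large $n$. By \eqref{length}, such points have zero length.

Next consider the points whose forward orbit falls into a singularity through a circle. At almost every one of them, $v$ is carried to the tangent of the circle. By \eqref{cross} it therefore spans a limit of lines $s$ of arbitrarily large norm, and by \eqref{hyp} it is uniformly transverse to the lines $u$ of the past. If the backward orbit returns infinitely often, $v$ is expanded backwards, and \eqref{length} applies again. If the backward orbit also ends at a circle, then almost everywhere $v$ also spans a limit of lines $u$, which is impossible. The remaining case is symmetric.

So $\mathcal H^1(\Gamma)=0$ for almost every $t$, and $\bar\varphi$ is almost everywhere constant on each component of $\Sigma$. Its flow-invariant extension is almost everywhere constant near every regular point of $M$. The regular points form a connected set. Hence $\bar\varphi$ is constant, and the flow is ergodic.
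\end{proof}

For Theorem B we need to repeat the construction without losing the exponent. Normalize the area of $\Sigma$ and put
$$\chi(g)=\inf_{n\ge1}\frac1n\int_\Sigma\log\|D\Phi^n\|.$$
This is the integrated Lyapunov exponent of the return map of $g$. It is positive when $g$ is hyperbolic.

\begin{lemma}\label{exp}
Let $g_0$ be a piecewise smooth hyperbolic system and let $\eps,\theta>0$. If $f$ is a sufficiently close smoothing of $g_0$, the system $g$ obtained from $f$ by Theorem \ref{main} can be chosen so that $\chi(g)>\chi(g_0)-\theta$.
\end{lemma}

\begin{proof}
Let $\theta'\ll\theta$. In the proof of Theorem \ref{main}, $c$ depends only on $\eps$, and $L$ may be as large as we wish. Take $L$ with $|\log c|/L\ll\theta'$.

By Theorem \ref{erg} and Oseledets' theorem, if $L$ is large, the following holds for $g_0$ outside a set of area $\theta'$. Every segment through the point, of length between $L$ and $2L$, has logarithmic norm at least $\chi(g_0)-\theta'$ times its number of steps. For a close smoothing $f$, the same holds with $2\theta'$ on a compact set $G$ of area greater than $1-2\theta'$, where the holonomies involved are smooth.

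Choose the preliminary impulses, $\rho$ and the neighborhood of $P$ so small that this property survives after removing a set of area $\theta'$ from $G$. We also require that the singular pieces, the columns shorter than $L$ and the columns near $P$ contain a proportion of the steps much smaller than $\theta'/|\log c|$. This is possible because area is preserved.

Where the plan is carried out, the norm of a column is at least a constant times $c^2$ times its unperturbed norm, since an inserted shear only increases the norm of its block. Cut a typical orbit of $g$ into maximal runs of pieces that follow the plan and stay away from $Z$. Inside each run, use the first part of Lemma \ref{glue}. Between runs, use \eqref{hyp} with the constant $K'$. The omitted matrices have norm at least $1$.

The frequency of the runs and of the omitted steps is $O(kL_3/L_*)$. We may increase $L_*$ without changing $K'$, so their cost is negligible. The steps in columns of the runs that miss $G$ have frequency $O(\theta')$. Summing, $\chi(g)\ge\chi(g_0)-O(\theta')$.
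\end{proof}

\begin{proof}[Proof of Theorem A]
Let $(\varphi_i)$ be a dense sequence in $C^0(M)$. Let $\mathcal O_{i,j}$ be the set of incompressible flows $X$ such that, for some $t>0$,
\begin{equation}\label{avg}
\left\|\frac1t\int_0^t\varphi_i\circ X_r\,dr-\int\varphi_i\,dm\right\|_{L^2(m)}<\frac1j.
\end{equation}
This set is open. Time averages have the same projection onto the invariant functions as $\varphi_i$. So by the mean ergodic theorem, $\bigcap_{i,j}\mathcal O_{i,j}$ is exactly the set of ergodic flows.

By Theorems \ref{main} and \ref{erg}, each $X_0$ as above is arbitrarily close, in the Lipschitz norm, to an ergodic system. This system satisfies \eqref{avg} for some $t$, and hence so do its close smoothings. These are smooth incompressible flows that are $C^1$ close to $X_0$. Thus each $\mathcal O_{i,j}$ is dense, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem B]
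Fix $X_0$ and $\eps>0$. Choose disjoint slices of the flow box over $\Sigma$, one for each $j\ge1$, ordered so that later impulses come last on $\Sigma_1$ and nearer to the boxes on the lids. Choose $\eps_j>0$ so small that applying Theorem \ref{main} with $\eps_j$ in the $j$-th slice, and smoothing, changes the field by less than $2^{-j}\eps$ in the $C^1$ norm.

Start from $f_0=X_0$. Inductively, let $g_j$ be a hyperbolic system obtained from $f_{j-1}$ by Theorem \ref{main}, and let $f_j$ be obtained by smoothing its new impulses. Put $\chi_0=\chi(g_1)/2>0$. Taking each smoothing close enough, Lemma \ref{exp} lets us keep $\chi(g_j)>\chi_0$ for all $j$. We can also ensure that
\begin{equation}\label{fin}
\int_\Sigma\log\|D\Phi_{f_j}^n\|\ge n\chi_0\qquad\text{for all }n\le j.
\end{equation}
Here we use that these integrands are uniformly integrable: the logarithmic norm of a step is bounded, except at crossings, where it is $O(1+|\log|x||)$.

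Since $g_j$ is ergodic, we may further assume that $f_j$ satisfies \eqref{avg} for all $i\le j$ and some $t=t_j$. We take all later displacements so small that this persists in the limit.

The fields $f_j$ converge in the $C^1$ topology to an incompressible flow $X$ within $\eps$ of $X_0$. It satisfies \eqref{avg} for all $i\le j$, so it is ergodic. Passing to the limit in \eqref{fin} gives $\chi(X)\ge\chi_0$. The return time is integrable, so the top exponent of the linear Poincar\'e flow is positive almost everywhere. Since the volume is preserved, the other exponent is its opposite.
\end{proof}

\end{document}
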